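\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{times}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb H}}
\def\H{{\mathcal H}}
\def\E{{\mathcal E}}
\def\K{{\mathcal C}}
\def\V{{\mathcal V}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[]{Symmetrization of Hessian energies by fast diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a fast diffusion flow decreases the energy of hyperbolic Hessian operators of divergence form whose degree is at most half the dimension. This gives the best constant in the critical Sobolev inequality for every such operator of degree below half the dimension, including the quaternionic and mixed Monge-Amp\`ere operators. In the borderline degree it gives sharp Moser-Trudinger inequalities. We also obtain a Schwarz symmetrization theorem, up to a dilation that tends to the identity in high dimensions. No symmetry is required of the function, the domain or the operator.
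\end{abstract}

\maketitle

\section{Introduction.}

The {\it Schwarz symmetrization} of a function $u$ on a bounded open set $\Omega$ in $\R^n$ is the increasing radial function $\hat u$ whose sublevel sets have the same volumes as those of $u$. If $u\leq 0$ vanishes on the boundary, passing to $\hat u$ lowers the Dirichlet integral and leaves the $L^q$-norms unchanged. This is how the best constants in the inequalities of Sobolev and Trudinger were found, \cite{Talenti}, \cite{Moser}.

Berman and Berndtsson, \cite{BB}, studied what remains of this principle for Monge-Amp\`ere energies. They proved it for $S^1$-invariant plurisubharmonic functions in the ball and for convex functions in the ball, and showed that it fails on balanced or convex domains other than ellipsoids. They deduced a sharp Moser-Trudinger inequality for $S^1$-invariant functions and asked if the symmetry is needed. Deng, Wang, Wang and Zhou, \cite{DWWZ}, have recently shown that it is not, by proving radial symmetry for the mean field equation. For the real $k$-Hessian operators the sharp inequalities are due to Wang, \cite{Wang}, and Tian and Wang, \cite{TW}. These results rest on large symmetry groups of the operators. For complex Hessian operators the estimates in \cite{DK}, \cite{AC} stop short of the critical exponent, as do those in \cite{Sroka} for the quaternionic Monge-Amp\`ere operator.

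In this paper we show that the sharp inequalities come from two algebraic properties that all these operators share. Let $F$ be a real homogeneous polynomial of degree $k\geq 1$ on the symmetric $n\times n$ matrices. We call $F$ a {\it Hessian operator} if
\begin{itemize}
\item[(H1)] $t\mapsto F(A+t\xi\xi^t)$ is affine for every $A$ and every $\xi\in\R^n$,
\item[(H2)] $F>0$ on positive definite matrices, and $t\mapsto F(A+tI)$ has only real zeros for every $A$.
\end{itemize}
The first condition says that $F(D^2u)$ has divergence form. The second is hyperbolicity, and makes the operator degenerate elliptic on the component $\K$ of $\{F>0\}$ that contains $I$. We let $\H(\Omega)$ be the class of $u\in C^2(\Omega)\cap C(\bar\Omega)$ that vanish on the boundary and satisfy $D^2u\in\bar\K$. Such functions are nonpositive by the maximum principle, and their {\it energy} is
$$
\E(u):=\int_\Omega(-u)F(D^2u)\,dx.
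$$
Our main result, Theorem 4.4, is that for every Hessian operator with $2k<n$ and every bounded open set,
\be
\E(u)\geq S\,\cp(F)\,\|u\|_{L^q}^{k+1},\qquad q=\frac{n(k+1)}{n-2k},
\ee
where
$$
S:=\Big(\frac{\pi(n-2k)}{k}\Big)^k\Big(\frac{\Gamma(n/2k)}{\Gamma(n/2k+n/2)}\Big)^{2k/n},\qquad
\cp(F):=\inf\{F(A);\ A>0,\ \det A=1\}.
$$
The constant is the best possible for each $F$. So a critical Sobolev inequality holds exactly when $\cp(F)>0$, and the best constant depends on the operator only through this number, which is a matrix version of the capacity of Gurvits, \cite{Gurvits}. For $2k=n$ we get the corresponding Moser-Trudinger inequality, with both constants sharp (Theorem 4.3).

The class of Hessian operators is large. It contains the elementary symmetric functions of the real, complex and quaternionic Hessians. It is closed under differentiation in a positive definite direction, so it contains the mixed operators such as $(dd^cu)^k\wedge\omega_1\wedge\dots\wedge\omega_{l-k}$ on $\C^l$, where the $\omega_j$ are arbitrary constant K\"ahler forms. By \cite{BKSSS} it also contains every sum of principal minors $\sum a_J\det A_J$, with $a_J\geq0$, for which $\sum a_Jx^J$ is a homogeneous stable polynomial. One may for instance let $J$ run over the spanning trees of a graph. For the quaternionic Monge-Amp\`ere operator on $\Q^k$, see \cite{Alesker}, scaled so that $F(I)=1$, inequality (1.1) reads
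$$
\int(-u)F(D^2u)\geq\frac{(2\pi)^k}{\sqrt{(2k+1)!}}\,\|u\|_{L^{2k+2}}^{k+1}.
$$

Since reflections and rotations are not available, we make $u$ radial by a flow instead. We let $|u|^q$ evolve by a fast diffusion equation that does not depend on $F$ except through its degree. The flow preserves the $L^q$-norm and converges to a radial function. It need not preserve the condition $D^2u\in\bar\K$, but we show in section 3 that it decreases the energy of the largest function below $u$ that satisfies this condition. The sign comes from an inequality for hyperbolic polynomials, Lemma 2.1, which is proved by recognizing a Pick function.

The use of fast diffusion to prove sharp inequalities for the Laplacian is well known, see \cite{CCL}. The divergence identity in section 2 is of Obata type. For the real $k$-Hessian operator, an identity of this kind and an inequality for Newton tensors underlie the Liouville theorems of Dai, Fu, Gui and Qin, \cite{DFGQ}. Differentiating the energy of an envelope is an idea of Berman and Boucksom, \cite{BerBou}.

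In section 5 we return to Schwarz symmetrization. After a normalization of $F$ we find a radial function $v$, with the same energy as $u$, such that
\be
|\{u<-t\}|\leq\Theta\,|\{v<-t\}|,\qquad \Theta<n+2.
\ee
Thus $\hat u$ lies above $v$ after a dilation by a factor less than $(n+2)^{1/n}$. This gives the Moser inequality with the critical constant, which is the inequality asked about in \cite{BB}, for all normalized operators with $2k=n$. It also gives an endpoint $L^\infty$-estimate when $2k<n$. We have not been able to decide if (1.2) holds with $\Theta=1$ for every $F$. We do not classify the extremal functions, and we do not treat the case $2k>n$.

\section{Hyperbolic operators}

We first recall the results of G\aa rding, \cite{Garding}, that we need. The set $\K$ is a convex cone, and by (H2) it contains the positive definite matrices. Moreover $F(A+iB)\neq0$ if $A$ is real and $B\in\K$, and $F'(A)[B]>0$ if $A,B\in\K$. We write $F'(A)[X]=\tr(T(A)X)$, so that $T(A)\geq0$ on $\bar\K$.

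Condition (H1) says that
\be
F(A+t\xi\xi^t)=F(A)+t\langle T(A)\xi,\xi\rangle .
\ee
Hence $F''(A)[\xi\xi^t,\xi\xi^t]=0$, and differentiating in $\xi$ we get $F''(A)[\xi\xi^t,\xi\eta^t+\eta\xi^t]=0$. This has two consequences. First, $T(A+t\xi\xi^t)\xi=T(A)\xi$. Second, since symmetric 3-tensors are spanned by cubes, $T(D^2u)$ is divergence free for smooth $u$. In particular $kF(D^2u)=\dv(T(D^2u)\nabla u)$, so $\int F(D^2u)$ is unchanged by compactly supported variations of $u$. Notice also that in any orthonormal basis $F$ restricts to a multiaffine polynomial with nonnegative coefficients on the diagonal matrices.

We assume from now on that $2k\leq n$, and put
$$
\kappa=k/n,\qquad b=n/2k\geq 1,\qquad N=b(k+1)=n/2+b.
$$
We say that $F$ is {\it normalized} if
$$
F(I)=1,\qquad T(I)=\kappa I.
$$
This is the central ray condition of Harvey and Lawson, \cite{HL}. Since $s\mapsto\log F(e^{sY})$ is convex, it means that $\cp(F)=1$ and that the infimum is attained at $I$. It holds, up to a constant factor, whenever $F$ is invariant under an irreducible group of orthogonal matrices. Except in subsection 4.1, $F$ will be normalized.

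If $u$ is radial, with $\nabla u=\lambda x$ and second radial derivative $\mu$, the remarks above give
\be
F(D^2u)=\lambda^k+\kappa\lambda^{k-1}(\mu-\lambda),\qquad T(D^2u)x=\kappa\lambda^{k-1}x,\qquad
\int_{B_r}F(D^2u)=|B_r|\lambda^k .
\ee
Let $\chi(w)=w^{1-b}/(1-b)$ if $b>1$ and $\chi(w)=\log w$ if $b=1$, so that $\chi'=w^{-b}$. Our model functions are
$$
U_D:=\chi(D+|x|^2/2),\quad D>0,\qquad\qquad G:=\chi(|x|^2/2).
$$
Their Hessians lie in $\bar\K$. We have $F(D^2G)=0$ outside the origin, and
\be
F(D^2U_D)=D(D+|x|^2/2)^{-n/2-1},\qquad\int_{\R^n}F(D^2U_D)=M:=2^{n/2}|B_1| .
\ee

The next lemma is the source of all the inequalities in this paper.

\begin{lma} Let $\Phi=\log F$. If $W\in\K$ and $X\geq0$, then
\be
-\Phi''(W)[X,W^2]\geq\kappa\tr X,\qquad\qquad \Phi'(W)[W^2]\geq\kappa\tr W.
\ee
\end{lma}
\begin{proof}
By continuity we may assume that $W$ is invertible and $X>0$. Put
$$
W(z)=(W^{-1}+zI)^{-1},\qquad \varphi(z)=\frac{F'(W(z))[X]}{F(W(z))} .
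$$
If $\im z>0$, the imaginary part of $W(z)$ is negative definite. The zeros $s_j$ of $s\mapsto F(W(z)+sX)$ then lie in the upper half plane, and so does $\varphi(z)=\sum(-1/s_j)$. Thus $\varphi$ is a real rational function that maps the upper half plane to itself, and therefore
$$
\varphi(z)=\alpha z+\beta-\sum\frac{r_j}{z-z_j}
$$
with $z_j$ real and $r_j\geq0$. In particular $\varphi'(0)\geq\alpha$. Since $zW(z)\to I$ at infinity and $\Phi'$ is homogeneous of degree $-1$, we have $\alpha=\Phi'(I)[X]=\kappa\tr X$. Since $W'(0)=-W^2$, the first inequality follows.

For the second, let $P(W)=\Phi'(W)[W^2]-\kappa\tr W$. Then
$$
P'(W)[Y]=\Phi''(W)[Y,W^2]+\Phi'(W)[WY+YW]-\kappa\tr Y.
$$
The first inequality gives $P'(W)[I]\leq-k+2k-k=0$, so $P(W+tI)$ decreases in $t$. Moreover $P(I)=0$, and $P'(I)=0$ because $\Phi''(I)[Y,I]=-\Phi'(I)[Y]$. Hence $P(W+tI)=tP(I+W/t)$ tends to zero, and $P(W)\geq0$.
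\end{proof}

\begin{prop} Let $A\in\bar\K$, let $X\geq0$ have rank at most one, and put $W=A+X$. Then
$$
Q(A,X):=\tr(T(A)W^2)-\kappa F(A)\tr W-\kappa F(W)\tr X\geq0.
$$
\end{prop}
\begin{proof}
We may assume that $A\in\K$. By (2.1), $F(W-X)=F(W)-F'(W)[X]$. Differentiating with respect to $W$ in a direction $Y$ we get
$$
F'(A)[Y]=F(A)\Phi'(W)[Y]-F(W)\Phi''(W)[X,Y].
$$
Taking $Y=W^2$ we see that
$$
Q=F(A)\big(\Phi'(W)[W^2]-\kappa\tr W\big)+F(W)\big(-\Phi''(W)[X,W^2]-\kappa\tr X\big),
$$
and both terms are nonnegative by the lemma.
\end{proof}

We apply this to functions $u=\chi(w)$ with $w>0$. With
$$
p=\nabla w,\qquad W=D^2w,\qquad X=b\,pp^t/w,\qquad A=W-X,
$$
we have $D^2u=w^{-b}A$. The velocity of our flow will be
$$
\V(u):=w^{-b}\big(w\Delta w-N|\nabla w|^2+Nx\cdot\nabla w-nw\big).
$$
It vanishes on $U_D$ and on $G$.

\begin{prop} For smooth $u=\chi(w)$,
\be
\V(u)F(D^2u)=\frac{w^{1-N}}{1-\kappa}\,Q(A,X)+\dv Y,
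\ee
where the vector field $Y$ depends only on $x$ and on the derivatives of $u$ of order at most two. Where $u$ is radial, with $\nabla u=\lambda x=\theta w^{-b}x$,
\be
Y=\lambda^kw^{-b}(\theta-1)(w-\theta|x|^2/2)\,x.
\ee
\end{prop}
\begin{proof}
Write $H=D^2u$, $F_u=F(H)$ and $T_u=T(H)$, and let
$$
J_1=T_uH\nabla u-F_u\nabla u,\qquad J_2=|\nabla u|^2T_u\nabla u,\qquad J=wJ_1+(b-1/2)w^bJ_2 .
$$
Since $T_u$ is divergence free, the third derivatives cancel in $\dv J_1$, and
$$
\dv J_1=\tr(T_uH^2)-F_u\tr H,\qquad\dv J_2=kF_u|\nabla u|^2+2\langle T_u\nabla u,H\nabla u\rangle .
$$
With $T=T(A)$ and $s=|p|^2/w$ this gives
\begin{multline*}
w^{N-1}\dv J=\tr(TA^2)+2b\langle Tp,Ap\rangle/w+b(b-1/2)s\langle Tp,p\rangle/w\\
-F(A)\tr A+\big(k(b-1/2)-1\big)sF(A).
\end{multline*}
By (2.1), $b\langle Tp,p\rangle/w=F(W)-F(A)$. The first three terms therefore add up to $\tr(TW^2)-s(F(W)-F(A))/2$. Since $\tr X=bs$, $\kappa b=1/2$ and $\kappa N=(k+1)/2$, we obtain
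$$
w^{N-1}\dv J=Q(A,X)-(1-\kappa)F(A)(\Delta w-Ns).
$$
This accounts for the first two terms of $\V(u)$.

The last two terms are handled by the Pohozaev identity. Put $\zeta=x\cdot\nabla u$, so that $\tr(T_uD^2\zeta)=2kF_u+x\cdot\nabla F_u$. Let
$$
Z=uT_u\nabla\zeta-\zeta T_u\nabla u-uF_ux,
$$
to which we add $2T_u\nabla u$ if $b=1$. In both cases $\dv Z=(2kw^{1-b}-(k+1)\zeta)F_u$. Hence (2.5) holds with $Y=-J/(1-\kappa)-bZ$. For radial $u$, (2.2) gives
$$
J=(1-\kappa)\lambda^{k+1}(\theta|x|^2/2-w)\,x,\qquad bZ=\lambda^kw^{-b}(w-\theta|x|^2/2)\,x,
$$
and (2.6) follows.
\end{proof}

\section{Symmetrization by fast diffusion}

For $f=\chi(w)$ we write $h=w-|x|^2/2$. The flow $\dot f=\V(f)$ is then
\be
\dot h=w\Delta h-N\nabla w\cdot\nabla h,\qquad\text{or}\qquad
\dot\rho=\tfrac{N}{N-1}\Delta\rho^{1-1/N}+N\dv(x\rho),
\ee
where $\rho=w^{-N}$. This is the fast diffusion equation in self-similar variables, and its exponent $1-1/N$ lies between $1-2/n$ and $1$. In this range the following facts are classical, see \cite{HP}, \cite{FK}, \cite{Vazquez}. For positive, continuous, bounded and integrable initial data there is a unique solution $\rho_t$. It is positive, bounded and continuous, it is smooth for $t>0$, and it obeys the comparison principle. Its integral is constant, and as $t\to\infty$ it converges uniformly to the stationary solution $(D+|x|^2/2)^{-N}$ with the same integral.

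We say that $f=\chi(w)$ is an {\it obstacle} if $w$ is positive and locally semiconcave on $\R^n$ and $h$ is bounded. A family of obstacles is {\it bounded} if $|h|$ and $1/w$ are uniformly bounded. Given an obstacle $f$, we let $f^\sharp$ be the model function $U_D$ determined by
\be
\int_{\R^n}w^{-N}=I(D):=\int_{\R^n}(D+|x|^2/2)^{-N}=(2\pi)^{n/2}\frac{\Gamma(b)}{\Gamma(N)}D^{-b}.
\ee

\begin{lma} The flow $f_t$ of an obstacle $f_0$ is a bounded family of obstacles. It tends uniformly to $f_0$ as $t\to0$ and to $f_\infty:=f_0^\sharp$ as $t\to\infty$.
\end{lma}
\begin{proof}
Only the bounds on $h$ need a proof, since they give $|f_t-U_1|\leq C(1+|x|^2)^{-b}$ and so turn local uniform convergence into uniform convergence. Comparison with a stationary solution gives $h_t\leq\sup h_0$. Let $h_0\geq-C$ with $C\geq 0$, and put $\beta=\delta e^{Kt}(1+|x|^2)^2$. Since $w>0$, the function $h+C+\beta$ is positive for large $|x|$. Suppose that it has a first zero. At that point $w$ and $\beta$ are at most $|x|^2/2$, $\nabla h=-\nabla\beta$, $|\nabla w|\leq3|x|$ and $\Delta h\geq-\Delta\beta$. By (3.1), $\dot h\geq-C'\beta$, where $C'$ depends only on $n$ and $N$. This is impossible if $K>C'$. Letting $\delta\to0$ we get $h_t\geq-C$.
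\end{proof}

We next attach an energy to an obstacle. The dual cone of $\K$ consists of positive semidefinite matrices, and it contains $I$ since $T(I)=\kappa I$. Call a continuous function $v$ {\it admissible} if it is a subsolution of $\tr(CD^2v)=0$ for every positive definite $C$ in the dual cone. For $v$ in $C^{1,1}$ this means that $D^2v\in\bar\K$ almost everywhere.

\begin{lma} Let $f$ be a function on $\R^n$ with $D^2f\leq KI$ that has an admissible minorant, and let $v$ be the supremum of all such minorants. Then $v$ is admissible and of class $C^{1,1}$, and $F(D^2v)=0$ almost everywhere on $\{v<f\}$.
\end{lma}
\begin{proof}
If $v_1$ and $v_2$ are admissible minorants, so is $(v_1(x+y)+v_2(x-y)-K|y|^2)/2$ for each fixed $y$. Hence $D^2v\leq KI$, and $v$ is continuous and admissible. In particular $\Delta v\geq0$, so $D^2v$ is bounded.

Suppose that $v(x_0)<f(x_0)$ and that $v$ has a second order Taylor polynomial $P$ at $x_0$ with $D^2P\in\K$. For small $\delta$, and then small $r$, the polynomial $P-2\delta|x-x_0|^2+\delta r^2$ is admissible, lies below $f$ on $B_r(x_0)$, and lies below $v$ on the boundary of this ball. Its maximum with $v$ gives a larger minorant, which is a contradiction.
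\end{proof}

Where $f$ is $C^2$, the derivatives of $v$ and $f$ up to order two agree almost everywhere on the contact set $\{v=f\}$.

The principle of the argument is now simple. The derivative of the energy of $v$ along the flow is $-(k+1)\int\dot fF(D^2v)$. The integrand vanishes outside the contact set, and on the contact set $\dot f=\V(v)$. Propositions 2.2 and 2.3 then show that the derivative is nonpositive. To justify this we must control what happens at infinity, which we do by a cutoff.

Fix a bounded family of obstacles, and let $R$ be large. Let $L$ be the value of $U_1$ on $\partial B_{3R}$ and put
$$
\psi=U_1-\epsilon(L-U_1),
$$
where $\epsilon=C_0$ if $b>1$ and $\epsilon=C_0/\log R$ if $b=1$. Then $\psi$ is admissible, and $\epsilon R^{2-2b}\to0$. If $C_0$ is large, $\psi\leq f$ on $B_{2R}$ for all $f$ in the family. Indeed, $|f-U_1|\leq C(1+|x|^2)^{-b}$, while $L-U_1\geq c(1+|x|^2)^{1-b}$ on $B_{2R}$, and in addition $L-U_1\geq\log R$ on $B_{\sqrt R}$ when $b=1$. Take a smooth function $0\leq\eta\leq1$, supported in $B_2$ and equal to one on $B_1$, and let
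$$
f^R=\psi+\eta(x/R)(f-\psi).
$$
Let $v_f$ be the envelope of $f^R$ given by Lemma 3.2. Since $\psi\leq v_f\leq f^R$, it equals $\psi$ outside $B_{2R}$. Hence
\be
\int_{B_{3R}}F(D^2v_f)\leq(1+\epsilon)^kM\leq C.
\ee
We define
$$
\E_R(f):=\int_{B_{3R}}(L-v_f)F(D^2v_f)-LM .
$$

\begin{lma} For $f$ and $g$ in the family,
\be
\E_R(f)-\E_R(g)\leq(k+1)\int_{B_{3R}}(g^R-f^R)F(D^2v_f).
\ee
In particular $|\E_R(f)-\E_R(g)|\leq C\sup|f-g|$, with $C$ independent of $R$.
\end{lma}
\begin{proof}
Let $v_0$ and $v_1$ be admissible $C^{1,1}$ functions on $\bar B_{3R}$, smooth near the boundary and equal to $L$ on it. Put $\varphi=v_1-v_0$ and $v_s=v_0+s\varphi$. Integration by parts gives
$$
\frac{d}{ds}\E(v_s-L)=-(k+1)\int\varphi F(D^2v_s),\qquad
\frac{d^2}{ds^2}\E(v_s-L)=(k+1)\int\langle T(D^2v_s)\nabla\varphi,\nabla\varphi\rangle .
$$
These identities hold for all smooth functions, and extend to our case by mollification in the interior. The second derivative is nonnegative, so
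\be
\E(v_0-L)-\E(v_1-L)\leq(k+1)\int(v_1-v_0)F(D^2v_0).
\ee
Take $v_0=v_f$ and $v_1=v_g$. Then (3.4) follows, since $v_g\leq g^R$ and since $F(D^2v_f)$ is carried by $\{v_f=f^R\}$. The last statement follows from (3.3).
\end{proof}

A {\it reference function} is a smooth admissible obstacle $g$ for which $h$ is constant outside a compact set. By (2.2), $F(D^2g)$ has total mass $M$. We put
$$
e(g):=\int_{\R^n}(-g)F(D^2g).
$$

\begin{lma} If $g$ is a reference function in the family, then $\E_R(g)\to e(g)$ as $R\to\infty$.
\end{lma}
\begin{proof}
The mass of $F(D^2g)$ outside $B_R$ is $O(R^{-2})$, and $L=O(\log R)$. Add a constant of size $O(R^{-2b})$ to $g$ so that it equals $L$ on $\partial B_{3R}$, and call the result $v_0$. Then $v_g\leq v_0+o(1)$ on $B_{3R}$, and (3.5) with $v_1=v_g$ gives $\E_R(g)\geq e(g)-o(1)$.

On the other hand $F(D^2v_g)$ equals $F(D^2g^R)$ on the contact set and vanishes outside it. So
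$$
\E_R(g)+LM\leq\int_{B_R}(L-g)F(D^2g)+\int_{B_{3R}\setminus B_R}|L-g^R|\,|F(D^2g^R)| .
$$
If $b>1$ the last integral is $O(R^{2-2b})$ by scaling. If $b=1$ it also tends to zero, because $g^R(Ry)-2\log R$ tends to $G(y)$ in $C^2$ on $1\leq|y|\leq3$, and $F(D^2G)=0$.
\end{proof}

We can now prove that the flow decreases the energy.

\begin{thm} Let $f_t$, $0\leq t\leq\infty$, be the flow of an obstacle, and assume that it is contained in the family. If $t_1<t_2$, then
$$
\limsup_{R\to\infty}\big(\E_R(f_{t_2})-\E_R(f_{t_1})\big)\leq0.
$$
In particular $e(f_0^\sharp)\leq\liminf\E_R(f_0)$.
\end{thm}
\begin{proof}
By Lemmas 3.1 and 3.3 we may assume that $0<t_1<t_2<\infty$. Write $v_t$ for the envelope of $f_t^R$. The function $\E_R(f_t)$ is Lipschitz on $[t_1,t_2]$. Applying (3.4) with $f=f_t$ and $g=f_{t-\delta}$ we find that for almost every $t$
\be
\frac{d}{dt}\E_R(f_t)\leq-(k+1)\int_{B_{3R}}\dot f_t^R\,F(D^2v_t).
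\ee

We claim that $\dot f^R_t-\V(f_t^R)$ tends to zero uniformly on $B_{3R}\times[t_1,t_2]$. It vanishes on $B_R$. The rescaled function $R^{-2}w_t(Ry)$ also solves (3.1), and it tends uniformly to $|y|^2/2$ on $1/2\leq|y|\leq4$. The equation is uniformly parabolic there, so by interior estimates all derivatives converge for $1\leq|y|\leq3$ and $t_1\leq t\leq t_2$. If $b=1$ it follows that $f_t^R(Ry)-2\log R$ tends smoothly to $G(y)$, and the claim holds since $\V(G)=0$. If $b>1$ it follows that $R^{2b-2}f_t^R(Ry)$ tends smoothly to a negative function, and then both $\dot f^R_t$ and $\V(f^R_t)$ are $O(R^{2-2b})$ on the annulus.

Since $\V(f_t^R)=\V(v_t)$ almost everywhere on the contact set, the claim and (3.3) give
$$
\int_{B_{3R}}\dot f_t^R\,F(D^2v_t)=\int_{B_{3R}}\V(v_t)F(D^2v_t)+o(1).
$$
Now mollify $v_t-\psi$, which has compact support, and integrate (2.5) over $B_{3R}$. The second derivatives converge boundedly and almost everywhere, so the integrated identity holds for $v_t$ itself. By Proposition 2.2 the last integral is therefore at least the flux through $\partial B_{3R}$ of the field $Y$ that belongs to $\psi$. On this sphere $w=1+|x|^2/2$ and $\theta=1+\epsilon$, so by (2.6) the flux is $O(\epsilon R^{2-2b})$, which tends to zero. Integrating (3.6) we get the first statement. The second follows from Lemma 3.4.
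\end{proof}

\section{Sharp Sobolev and Moser-Trudinger inequalities.}

Let $u\in\H(\Omega)$ have finite energy, and put
$$
m(t):=\int_{\{u<-t\}}F(D^2u),\qquad\text{so that}\qquad\E(u)=\int_0^\infty m(t)\,dt.
$$
We turn $u$ into an obstacle by pushing it down through a reference function. In this section we only need the case $\tau=0$, $a=1$ of the next proposition, where the last term in (4.1) is $\E(u)$.

\begin{prop} Let $g$ be a reference function and let $c>\sup_\Omega g$. Let $\tau\geq0$ be a nondecreasing function on $[0,a]$. For $0\leq l\leq a$ put
$$
g_l=\min\Big(g,\ c+\int_0^l\tau+lu\Big)
$$
in $\Omega$, and $g_l=g$ outside $\Omega$. Then
\be
e(g_a^\sharp)\leq e(g)+(k+1)\int_0^al^k\int_{\tau(l)}^\infty m(s)\,ds\,dl .
\ee
\end{prop}
\begin{proof}
The $g_l$ equal $g$ near $\partial\Omega$, so they form a bounded family of obstacles, with $g_0=g$. We enlarge the family by the flow of $g_a$, and take $R$ so large that $\Omega\subset B_R$. Let $O_l$ be the open set where $g_l<g$. If $l'<l$, then $g_{l'}-g_l\leq0$ outside $O_l$. On $O_l$ we have
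$$
g_{l'}-g_l\leq(l-l')(-u-\tau(l'))_+,\qquad F(D^2v_{g_l})\leq l^kF(D^2u).
$$
Hence (3.4) gives
$$
\E_R(g_l)-\E_R(g_{l'})\leq(k+1)(l-l')\,l^k\int_{\tau(l')}^\infty m(s)\,ds .
$$
Summing over finer and finer partitions of $[0,a]$, we bound $\E_R(g_a)-\E_R(g)$ by the last term in (4.1). Now let $R\to\infty$ and use Lemma 3.4 and Theorem 3.5.
\end{proof}

\begin{thm} If $F$ is normalized and $2k<n$, then $\E(u)\geq S\|u\|_{L^q}^{k+1}$ for all $u\in\H(\Omega)$. The constant is the best one that works for all balls.
\end{thm}
\begin{proof}
Here $q=N/(b-1)$ and $|\chi(w)|^q=(b-1)^{-q}w^{-N}$, so $f^\sharp$ has the same $L^q$-norm as $f$. By (2.3) and (3.2),
\be
e(U_D)=\frac{D\,I(D)}{b-1}=S\,\|U_D\|_{L^q}^{k+1},\qquad S=(b-1)^kI(1)^{1/b},
\ee
and this $S$ is the constant in the introduction. Apply Proposition 4.1 with $g=U_D$, $c=0$, $\tau=0$ and $a=1$. Since $|g_1|\geq|u|$ on $\Omega$,
$$
S\|u\|_{L^q}^{k+1}\leq e(g_1^\sharp)\leq e(U_D)+\E(u),
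$$
and $e(U_D)\to0$ as $D\to\infty$. For the last statement, subtract from $U_1$ its value on $\partial B_r$ and let $r\to\infty$.
\end{proof}

When $2k=n$ we have $N=k+1$ and $M=(2\pi)^k/k!$. We write $H_k=1+1/2+\dots+1/k$.

\begin{thm} Let $F$ be normalized, let $2k=n$, and let $B$ be a ball that contains $\Omega$. Then for all $u\in\H(\Omega)$
$$
\log\frac1{|B|}\int_\Omega e^{-(k+1)u}\leq\frac{\E(u)}M+H_k .
$$
For $\Omega=B$ neither the factor $1/M$ nor, given this factor, the constant $H_k$ can be lowered.
\end{thm}
\begin{proof}
Now $I(D)=M/D$. Differentiating the integral of $(1+|x|^2/2)^{-N}$ with respect to $N$ we get $e(U_1)=-MH_k$, and by scaling
\be
e(U_D)=M\log(I(D)/M)-MH_k .
\ee
Let $B$ be centered at the origin and let $c_0$ be the value of $G$ on $\partial B$, so that $|B|=Me^{kc_0}$. Let $g$ be a smooth convex nondecreasing function of $G$ that is constant near the origin, equals $G$ for $G\geq c_0+\delta$, and satisfies $g\geq c_0$. It is a reference function with $e(g)\leq-Mc_0$. Apply Proposition 4.1 with $c=c_0+2\delta$, $\tau=0$ and $a=1$. If $g_1^\sharp=U_D$, then $I(D)\geq e^{-Nc}\int_\Omega e^{-Nu}$, so (4.3) gives
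$$
\log\int_\Omega e^{-Nu}\leq Nc-c_0+\log M+H_k+\E(u)/M.
$$
The inequality follows as $\delta\to0$. If $u$ is $U_D$ minus its value on $\partial B$, both sides equal $c_0-\log D+o(1)$ as $D\to0$. This proves the last statement.
\end{proof}

For the complex Monge-Amp\`ere operator, $F(D^2u)\,dx/M$ is $(dd^cu)^k$ with $dd^c=i\partial\bar\partial/2\pi$. In that case Theorem 4.3 is the inequality conjectured in \cite{BB2} and proved in \cite{DWWZ}.

\subsection{Other operators.}

We now remove the normalization.

\begin{thm} Let $F$ be any Hessian operator with $2k<n$. Then for every bounded open set $\Omega$ and every $u\in\H(\Omega)$,
$$
\E(u)\geq S\,\cp(F)\,\|u\|_{L^q}^{k+1}.
$$
No larger constant works for all ellipsoids.
\end{thm}

A change of variables $\gamma\in SL(n,\R)$ replaces $F$ by the Hessian operator $F_\gamma(A)=F(\gamma^tA\gamma)$. If the infimum defining $\cp(F)$ is attained, at $\gamma^t\gamma$, then $F_\gamma/\cp(F)$ is normalized and Theorem 4.2 applies. The general case is reduced to this one by the next lemma.

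\begin{lma} Every Hessian operator $F$ is a limit of Hessian operators $F^\epsilon$ for which the infimum is attained and $\cp(F^\epsilon)\geq\cp(F)$.
\end{lma}
\begin{proof}
Let $\xi\perp\eta$ and $\gamma_t=I+t\xi\eta^t$. We first show that the average $\tilde F$ of $F_{\gamma_t}$ over $|t|\leq\epsilon$ is a Hessian operator. Only the condition on the zeros is not obvious, and it suffices to prove that $\tilde F(Z)\neq0$ when $\im Z>0$. With $y=Z\xi$ and $\alpha=\xi^tZ\xi\neq0$,
$$
\gamma_t^tZ\gamma_t=Z-yy^t/\alpha+(y+t\alpha\eta)(y+t\alpha\eta)^t/\alpha .
$$
By (2.1), $P(t)=F_{\gamma_t}(Z)$ is a polynomial of degree at most two. It has no real zeros. Its coefficient of $t^2$ is a limit of zero free holomorphic functions of $Z$, so by Hurwitz's theorem it vanishes either identically or nowhere. In the second case $P$ has one zero in each half plane, since this is so for $Z=iI$. In both cases the argument of $P$ varies by less than $\pi$ on $[-\epsilon,\epsilon]$, so the average of $P$ is not zero.

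Choose a finite sequence of such one parameter groups whose product is all of $SL(n,\R)$, and let $F^\epsilon$ be the result of averaging over each of them in turn. Then $F^\epsilon\to F$ and $\cp(F^\epsilon)\geq\cp(F)$. Since $F$ is multiaffine on diagonal matrices, it is positive on some orthogonal projection of rank $k$. So for any such projection $\Pi$, the value $F_\gamma(\Pi)$ is a nonnegative polynomial in the parameters that is not identically zero, and $F^\epsilon(\Pi)>0$. By compactness, $F^\epsilon$ dominates a positive multiple of the $k$th elementary symmetric function on positive matrices. It is therefore proper on $\{\det A=1\}$.
\end{proof}

\noindent{\it Proof of Theorem 4.4.} Let $u'=u+\delta+\delta'|x|^2$. On the set $\{u'<0\}$, which is relatively compact in $\Omega$, the Hessian of $u'$ stays in a compact subset of $\K$. For small $\epsilon$ it therefore lies in the cone of $F^\epsilon$. Apply the inequality for $F^\epsilon$ to $u'$ on this set, and let $\epsilon$, $\delta'$ and $\delta$ tend to zero in this order.

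If $\cp(F)=0$, the functions $|\gamma x|^2-1$ show that no positive constant works. If $\cp(F)>0$, Ekeland's principle gives a sequence $\gamma_j$ such that $F_{\gamma_j}(I)\to\cp(F)$ and such that the gradient of $F_{\gamma_j}$ at $I$ tends to $\cp(F)\kappa I$. By (2.1) the values of $F_{\gamma_j}/\cp(F)$ on radial functions tend to those in (2.2). So each test function in the proof of Theorem 4.2 is admissible for $F_{\gamma_j}$ when $j$ is large, and in the limit its energy is multiplied by $\cp(F)$.
\qed

\section{Schwarz symmetrization}

Let $F$ be normalized again. If $2k<n$ put $c_0=0$. If $2k=n$ let $B$ and $c_0$ be as in the proof of Theorem 4.3. Consider radial functions
$$
v=-\phi(c_0-G),
$$
where $\phi$ is concave and nondecreasing with $\phi(0)=0$. They are defined on $\R^n$ in the first case and on $B$ in the second, and they are admissible. For smooth $\phi$, (2.2) shows that the mass of $F(D^2v)$ on $\{c_0-G>y\}$ is $M\phi'(y)^k$. Hence
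$$
\E(v)=M\int_0^\infty(\phi')^{k+1}dy,
$$
and we take this as the definition of the energy for general $\phi$.

Given $u\in\H(\Omega)$ of finite energy, we choose $\phi$ so that $v$ has the same function $m(t)$ as $u$. Notice that $m(t)>0$ for $t<\sup|u|$, since $u-\delta|x|^2$ has an interior minimum in $\{u<-t\}$ for small $\delta$. Put
$$
\lambda(s)=(M/m(s))^{1/k},\qquad y(t)=\int_0^t\lambda(s)\,ds,
$$
and let $\phi$ be the inverse of the convex function $y$, extended as a constant if $y$ is bounded. Then $\E(v)=\int m\,dt=\E(u)$. Finally put
$$
\Theta=\Big(\frac{\Gamma(b+n/2)}{\Gamma(b)\Gamma(1+n/2)}\Big)^{1/(b-1)}\quad\text{if }b>1,\qquad\qquad\Theta=e^{H_k}\quad\text{if }b=1.
$$
With $\Psi=\Gamma'/\Gamma$, the number $\log\Theta$ is the mean over $[1,b]$ of the decreasing function $\Psi(s+n/2)-\Psi(s)$. So $\log\Theta\leq\Psi(1+n/2)-\Psi(1)<\log(n+2)$.

\begin{thm} For every $t>0$ we have $|\{u<-t\}|\leq\Theta\,|\{v<-t\}|$.
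\end{thm}
\begin{proof}
Fix $t<\sup|u|$ and write $y=y(t)$ and $K=\{u<-t\}$. We first replace $u$ by a smooth convex nondecreasing function of $u$ that equals $u$ outside $K$ and is at least $-t-\delta$. The new function is at most $-t$ on $K$. Its mass function is still $m(s)$ for $s<t$, and it vanishes for $s\geq t+\delta$. Apply Proposition 4.1 to it with
$$
a=\lambda(t),\qquad\tau(l)=|\{s\in(0,t);\ \lambda(s)\leq l\}| .
$$
Since $\int_0^a(t-\tau)\,dl=y$, we have $g_a\leq c-y$ on $K$. By Fubini's theorem the last term in (4.1) is
$$
\int_0^t\lambda^{k+1}m\,ds+O(\delta)=My+O(\delta).
$$

If $b>1$, choose $g$ and $c$ as in the proof of Theorem 4.2. In the limit we get $Sy^{k+1}|K|^{1-1/b}\leq My$. On the other hand
$$
|\{v<-t\}|^{1-1/b}=|\{G<-y\}|^{1-1/b}=M^{1-1/b}((b-1)y)^{-k}.
$$
By (4.2) the theorem follows, with $\Theta=(M/I(1))^{1/(b-1)}$ as stated. If $b=1$, choose $g$ and $c$ as in the proof of Theorem 4.3. Then (4.3) gives $|K|\leq e^{H_k}|B|e^{-ky}$, and $|B|e^{-ky}$ is the volume of $\{v<-t\}$.
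\end{proof}

Estimates in which the constant in front does not matter are now reduced to one variable. For the first of them we follow the route taken for the complex Monge-Amp\`ere operator in \cite{BB} and \cite{DWWZ}.

\begin{cor} If $2k=n$, $\Omega\subset B$, and $u\in\H(\Omega)$ has energy $\E(u)\leq M$, then
$$
\int_\Omega e^{k(-u)^{(k+1)/k}}\leq C_k|B| .
$$
\end{cor}
\begin{proof}
By Theorem 5.1 the integral is at most $\Theta|B|\int_0^\infty e^{k\phi^{(k+1)/k}-ky}\,k\,dy$. The function $\phi_1(s)=k^{k/(k+1)}\phi(s/k)$ satisfies $\phi_1(0)=0$ and $\int(\phi_1')^{k+1}\leq1$. Moser's lemma, \cite{Moser}, says that $\int_0^\infty e^{\phi_1^{(k+1)/k}-s}ds$ is then bounded by a constant that depends only on $k$.
\end{proof}

By Young's inequality, a constant larger than $k$ in the exponent would contradict the sharpness in Theorem 4.3. We end with the a priori estimate for $2k<n$.

\begin{cor} Let $2k<n$ and $u\in\H(\Omega)$, and let $f^*$ be the decreasing rearrangement of $F(D^2u)$. Then
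$$
\sup|u|\leq C_{n,k}\int_0^\infty\Big(\int_0^sf^*\Big)^{1/k}s^{2/n-1/k}\,\frac{ds}s .
$$
\end{cor}
\begin{proof}
We may assume that $F(D^2u)$ is integrable, so that the energy is finite. We have $\sup|u|=\int\phi'\,dy$ and $M\phi'(y(t))^k=m(t)$. By Theorem 5.1, $m(t)\leq\int_0^sf^*$ with $s=\Theta|\{G<-y(t)\}|$. Since $y$ is a constant multiple of $s^{2/n-1/k}$, a change of variables completes the proof.
\end{proof}

The right hand side is finite when $F(D^2u)^{1/k}$ lies in the Lorentz space $L^{n/2,1}$. This is the same condition as for the Laplacian, and the constant depends neither on the domain nor on the normalized operator. For the quaternionic Monge-Amp\`ere equation it is the endpoint of the range $F(D^2u)\in L^p$, $p>2$, found in \cite{Sroka}.

\def\listing#1#2#3{{\sc #1}:\ {\it #2}, \ #3.}

\end{document}
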